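# Restricted permutations of $\mathbb Z^d$: uniqueness of the measure of maximal entropy and strict minimality of simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset\mathbb Z^d$, $d\ge2$, be a finite set whose differences generate $\mathbb Z^d$. We prove that the shift of permutations with displacements in $A$ has a unique measure of maximal entropy, and that periodic points equidistribute to it. This was known for the two exactly solvable planar sets. The new cases include the dimer model on $\mathbb Z^d$ for every $d\ge3$. We also prove the converse of Elimelech's theorem on affinely independent sets: among sets of a given size, they are exactly the sets of least entropy.

## 1. Introduction

For a finite nonempty $A\subset\mathbb Z^d$, let $\Omega(A)$ be the shift of finite type formed by the permutations $\pi$ of $\mathbb Z^d$ with $\pi(u)-u\in A$ for all $u$ [SS]. Let $h(A)$ be its topological entropy.

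Following [E], we identify $\Omega(A)$ with the perfect matchings of a bipartite graph $G_A$. This graph has black vertices $u^\bullet$, white vertices $u^\circ$, and an edge $u^\bullet(u+a)^\circ$ with *label* $a$ for each $u\in\mathbb Z^d$ and $a\in A$. Write $\omega_M(u)$ for the label of the edge of $M$ at $u^\bullet$. The *drift* of an invariant measure is $\mathbb E\,\omega_M(0)$. It is *interior* if it lies in the interior of $\operatorname{conv}A$.

Call $A$ *spanning* if $A-A$ generates $\mathbb Z^d$. Translating $A$ and passing to the group generated by $A-A$ does not change $h(A)$, because $\Omega(A)$ is a product over cosets. So every set reduces to a spanning one, with $d$ equal to its affine dimension $\dim A$.

A spanning set is *exceptional* if $d=2$ and it is the vertex set of a triangle of area $1/2$ or a parallelogram of area $1$. Then $G_A$ is the honeycomb or the square lattice.

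For a finite-index subgroup $\Lambda$, let $\operatorname{Fix}_\Lambda(A)$ be the set of $\Lambda$-periodic points. We write $\Lambda\to\infty$ when the length of its shortest nonzero vector tends to infinity.

### Previous results

* Elimelech [E] proved that $h$ is invariant under injective affine maps. Hence all affinely independent $n$-point sets have the same entropy $h_n$. He computed $h$ for the exceptional sets; $h_3$ is the logarithmic Mahler measure of $1+x+y$. For these sets he showed, building on [SS], that periodic points grow at rate $h$. He left open the general relation between $h$, periodic points and permutations of boxes. Li and Schmidt [LiS] list the periodic question as open even for $d=2$.
* Csikvári proved convergence of the perfect matching entropy for vertex-transitive bipartite graphs [C1], and a non-strict inequality for 2-lifts [C2]. He [He] recently applied the latter to the dimer constant of $\mathbb Z^3$.
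* For the exceptional sets, uniqueness of the measure of maximal entropy follows from the theory of height functions [Sh, KOS].
* For dimers on $\mathbb Z^3$, Chandgotia, Sheffield and Wolfram [CSW] proved that maximal entropy is a strictly concave function of the interior drift. They also proved that ergodic Gibbs measures with interior drift maximize entropy for that drift. They left uniqueness of these measures open.

### New results

**Theorem A.** *Let $d\ge2$, and let $A$ be spanning and not exceptional.*

1. *$\Omega(A)$ has a unique measure of maximal entropy $\mu_A$.*
2. *The uniform measure on $\operatorname{Fix}_\Lambda(A)$ converges weakly to $\mu_A$ as $\Lambda\to\infty$.*
3. *For every interior $s$, exactly one invariant measure maximizes entropy among those with drift $s$. The maximal entropy is strictly concave in $s$ on the interior.*
4. *All these measures have completely positive entropy, and hence are mixing [RW].*

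With the known exceptional cases, uniqueness therefore holds for every spanning set when $d\ge2$. It fails for $d=1$: the set $\{0,1,2,3\}$ has maximal measures with drifts $1$ and $2$ [SS].

Dimers on $\mathbb Z^d$ are the case $A=\{\pm e_i-e_1\}$, viewed in the even sublattice. So for every $d\ge3$, uniform dimer covers of the tori $(\mathbb Z/2n\mathbb Z)^d$ have a local limit, which is mixing. Combined with the result of [CSW] quoted above, part 3 shows that *dimers on $\mathbb Z^3$ have exactly one ergodic Gibbs measure for each interior mean current.*

**Theorem B.** *Every $n$-point set $A$ satisfies $h(A)\ge h_n$, with equality if and only if $A$ is affinely independent. More generally, if an affine map $\phi$ between lattices is injective on $A$, then $h(\phi A)\ge h(A)$. This inequality is strict if $\dim A\ge3$ and $\dim\phi A<\dim A$.*

The new content of Theorem B is strictness. We also prove the following. Its first part answers the periodic question, but is a short consequence of the method of [C1].

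**Proposition C.** *For every $A$, we have $[\mathbb Z^d:\Lambda]^{-1}\log|\operatorname{Fix}_\Lambda(A)|\to h(A)$ as $\Lambda\to\infty$. If $0\in A=-A$, the number of $A$-restricted permutations of a box also grows at rate $h(A)$ as all its sides tend to infinity.*

### Method

We superimpose two maximal matchings and show that exchanging them along the infinite paths of their union preserves their joint law. Such exchanges were used in [CSW], following the cluster swapping of [Sh]. There are two new steps.

* For a path of positive density, we join segments from two independent copies into a cycle and obtain an impossible gain of entropy (Section 3).
* For paths of density zero, we bring four rays to a finite switch that can pair them in all three ways (Section 5).

## 2. Preliminaries

In Sections 2–6, $d\ge2$, the set $A$ is spanning, $G=G_A$, $\Omega=\Omega(A)$, and weights $w:A\to(0,\infty)$ are fixed. Let $B_R=[-R,R]^d\cap\mathbb Z^d$. Densities are taken along these cubes, $\langle\cdot\rangle_R$ is the average over $B_R$, and $T_u$ is the shift moving $u$ to $0$.

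For jointly stationary finite-valued fields, $h(Y)$ denotes entropy per site, and
$$h(Y\mid Z)=h(Y,Z)-h(Z)=\lim_R |B_R|^{-1}H(Y|_{B_R}\mid Z).$$
We also use this notation for fields stationary under a finite-index subgroup. Averaging their laws over translates does not change entropy per site.

A stationary $X=(M_1,\dots,M_k)\in\Omega^k$, or its law, is *optimal* if it maximizes
$$h(X)+\sum_i\mathbb E\log w(\omega_{M_i}(0)).$$
The maximum is $k$ times the maximum for $k=1$. Thus products, marginals and almost all ergodic components of optimal laws are optimal.

We use the Lanford–Ruelle theorem [LR, R], which holds for every shift of finite type. Here it says that **optimal laws are Gibbs**: given the configuration outside a finite set, each valid completion has probability proportional to the product of its edge weights.

We mostly consider triples $X=(M,M',M'')$. The third matching is a spectator, used only to prove independence in Section 6.

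A *2-factor* is a function from the edges to $\{0,1,2\}$ with sum $2$ at every vertex. Its components are doubled edges, even cycles, and bi-infinite paths, which we call *lines*. The 2-factor of $X$ is $M+M'$. Direct the edges of $M$ from black to white, and those of $M'$ from white to black. Splitting a 2-factor into an ordered pair of perfect matchings is then the same as orienting its cycles and lines.

To *flip* a set $\sigma$ of edges is to exchange $M$ and $M'$ on it. The result is written $X^\sigma$. For a line $\gamma$, we write $u\in\gamma$ if $u^\bullet$ lies on $\gamma$. A *finite modification* changes finitely many edges.

**Lemma 1.** *Let $X$ be stationary.*

*(a) If $X$ is optimal, $(X,Y)$ is stationary, and $Y$ is obtained from $X$ by flipping some lines, then $Y$ is optimal.*

*(b) Almost surely every line has a density (compare [BK]).*

*Proof.* (a) Only $O(R^{d-1})$ lines meet $B_R$, so $h(X\mid Y)=h(Y\mid X)=0$. The weight term is unchanged.

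(b) Give the lines independent fair bits. By the ergodic theorem, the union of the lines with bit $1$ has a density. Changing the bit of the line through a given vertex preserves the law, so the altered union also has a density. Subtract. ∎

A line is *thick* if its density is positive, and *thin* otherwise.

## 3. Flipping a distinguished line

**Proposition 2.** *Let $(X,\gamma)$ be stationary, where $X\in\Omega^3$ is optimal and $\gamma$ is a line of $X$. Then $X^\gamma$ has the same law as $X$.*

*Proof.* By ergodic decomposition, assume that $(X,\gamma)$ is ergodic. Stationarity gives $\mathbb P(0\in\gamma)>0$. Suppose the two laws differ.

Regard $X$ as a $0$–$1$ function on $E(G)\times\{1,2,3\}$. For a finite subset $F$ of this set and a nonnegative function $Z$, put
$$f_u(Z)=\mathbf 1\{Z\text{ vanishes on }F+u\},\qquad a_R(Z)=\langle f_u(Z)\rangle_R.$$
By inclusion–exclusion, we can choose $F$ so that
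$$\beta:=\mathbb P(0\in\gamma)\big(\mathbb Ef_0(X)-\mathbb Ef_0(X^\gamma)\big)\ne0.$$
Note that $f_u(Z+Z')=f_u(Z)f_u(Z')$. Let $(X_1,\gamma_1)$ and $(X_2,\gamma_2)$ be independent copies of $(X,\gamma)$.

**Step 1: flipped rays are visible in the sum.** When $0\in\gamma$, let $X^+$ and $X^-$ be obtained by flipping the forward and the backward ray from $0^\bullet$, respectively. Define $\alpha(u),\tilde\alpha(u),\alpha^\pm(u)$ as $\mathbb E[\mathbf 1_{0\in\gamma}f_u(Z)]$ for $Z=X,X^\gamma,X^\pm$.

Unless $F+u$ meets both rays, the restrictions of $X^+,X^-$ to it are those of $X,X^\gamma$ in some order. By stationarity, the probability of meeting both is at most the probability that $(-u)^\bullet$ lies on the finite segment of $\gamma$ spanned by its edges in $F$. This tends to $0$ as $|u|\to\infty$. Hence
$$\alpha^++\alpha^-=\alpha+\tilde\alpha+o(1).$$
The ergodic theorem also gives $\langle\alpha-\tilde\alpha\rangle_R\to\beta$.

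By Lemma 1(a), we may interchange $X$ and $X^\gamma$. So assume that $\langle\alpha^2\rangle_R\ge\langle\tilde\alpha^2\rangle_R$ for infinitely many $R$, and consider only such $R$. Since $\alpha^+\alpha^-\le(\alpha^++\alpha^-)^2/4$,
$$\langle\alpha^2-\alpha^+\alpha^-\rangle_R\ge\tfrac12\langle\alpha^2-\tilde\alpha^2\rangle_R+\tfrac14\langle(\alpha-\tilde\alpha)^2\rangle_R-o(1)\ge\tfrac14\beta^2-o(1).$$
By independence, the left side is the expectation of
$$\mathbf 1_{0\in\gamma_1\cap\gamma_2}\big(a_R(X_1+X_2)-a_R(X_1^++X_2^-)\big),$$
a variable that is at most $1$. Put $\eta=\beta^2/10$. For large $R$, the event
$$D_R=\{0\in\gamma_1\cap\gamma_2,\ \ a_R(X_1^++X_2^-)\le a_R(X_1+X_2)-\eta\}$$
therefore has probability at least $\eta$.

**Step 2: closing the rays into a cycle.** We claim that there is $c_0>0$ with the following property. For each such $R$, there are $v\neq0$, $K$, and an event $E$ with $\mathbb P(E)\ge c_0$, on which:

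* $\gamma_1$ contains a directed segment $\sigma_1$ from $0^\bullet$ to $v^\bullet$;
* $\gamma_2$ contains a directed segment $\sigma_2$ from $v^\bullet$ to $0^\bullet$;
* both segments lie in $B_K$, and $a_R(X_1^{\sigma_1}+X_2^{\sigma_2})\le a_R(X_1+X_2)-\eta$.

Number the black vertices of $\gamma$ consecutively in its direction. Let $t(u)$ be the number of the one nearest to $u$, with ties broken lexicographically. The differences of $t$ are well defined and stationary.

Edges have bounded length, so $|t(v)-t(0)|\to\infty$ in probability as $|v|\to\infty$. The law of $t(v+u)-t(v)$ does not depend on $v$. Thus $g_v=\mathbf 1\{t(v)>t(0)\}$ satisfies, for fixed $u$ and $|v|\to\infty$,
$$\|g_{v+u}-g_v\|_2\to0,\qquad \|g_v\circ T_u-g_v\|_2\to0,\qquad \mathbb Eg_v+\mathbb Eg_{-v}\to1.\tag{1}$$

Because $d\ge2$, we can walk from $v$ to $-v$ by unit steps while staying far from $0$. So (1) yields $v_n\to\infty$ with $\mathbb Eg_{v_n}\to1/2$. Every weak $L^2$ limit point of $g_{v_n}$ is invariant, hence equals $1/2$. For the two independent copies it follows that
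$$g^{(1)}_{v_n}\big(1-g^{(2)}_{v_n}\big)\to\tfrac14\quad\text{weakly}.$$
Therefore $\lim_n\mathbb P(D_R,\ g^{(1)}_{v_n}=1,\ g^{(2)}_{v_n}=0)\ge\eta/4$.

Choose $J$, independently of $R$, so that the stationary set $\gamma_1\cap\gamma_2\subset\mathbb Z^d$ is nonempty and misses $B_J$ with probability at most $\eta/8$. The same bound holds for $v_n+B_J$. By (1), for large $n$ some $v\in v_n+B_J$ makes $D_R$ and the first two conditions hold with probability at least $\eta/(9|B_J|)$.

The lengths of the segments tend to infinity with $n$, and $a_R$ depends on finitely many edges. Taking $n$ and then $K$ large proves the claim, with $c_0=\eta/(10|B_J|)$.

**Step 3: counting entropy.** Take $L$ much larger than $R$ and $K$. Put $\delta=1/|B_L|$ and $q=1/32$. At each $b\in(2L+1)\mathbb Z^d$ where the translate of $E$ occurs, flip the two corresponding segments with probability $q$, independently for different $b$. Let $I_b$ indicate that this was done. Call the results $Z_1,Z_2$, and put $\Sigma=Z_1+Z_2$.

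When $I_b=1$, the first coordinate of $Z_1$ has degree $0$ at $b^\bullet$ and degree $2$ at $(b+v)^\bullet$. For $Z_2$ these degrees are reversed. The second coordinates behave oppositely, and all other degrees are $1$. So each of the three coordinates of $\Sigma$ is a 2-factor.

From $(Z_1,Z_2)$ we can read off $I$. We can then recover $(X_1,X_2)$, because a segment of a line is determined by its endpoints. With $H_2$ denoting binary entropy,
$$h(Z_1,Z_2)\ge h(X_1,X_2)+\delta\,\mathbb P(E)H_2(q).\tag{2}$$

Let $\kappa$ be the mean number of cycles per site in the three coordinates of $\Sigma$. Orienting their cycles and lines independently and uniformly gives a random element of $\Omega^6$. It has the same mean log weight as $(X_1,X_2)$, and entropy at least $h(\Sigma)+\kappa\log2$. Since $(X_1,X_2)$ is optimal,
$$h(\Sigma)+\kappa\log2\le h(X_1,X_2).\tag{3}$$

Along each cycle or line of $\Sigma$, edges belong alternately to $Z_1$ and $Z_2$. The only exceptions are two vertices in each of two coordinates for each $b$ with $I_b=1$. Cut at these vertices. Each piece has at most two assignments, and pieces leaving a large cube contribute only a boundary term. Hence
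$$h(Z_1,Z_2)\le h(\Sigma)+\delta H(I_0\mid\Sigma)+\big(\kappa+4\delta q\,\mathbb P(E)\big)\log2.\tag{4}$$
Since $H_2(q)\ge5q\log2$, inequalities (2)–(4) give
$$H(I_0\mid\Sigma)\ge c_0q\log2.\tag{5}$$

On the other hand, $a_R(\Sigma)=a_R(X_1+X_2)$ if $I_0=0$, and $a_R(\Sigma)$ is smaller by at least $\eta$ if $I_0=1$. For large $L$, we always have $|a_L(\Sigma)-a_L(X_1+X_2)|<\eta/4$. Thus
$$I_0=\mathbf 1\{a_L(\Sigma)-a_R(\Sigma)>\eta/2\}$$
unless $|a_L(X_1+X_2)-a_R(X_1+X_2)|>\eta/4$. By the ergodic theorem, that exception has probability tending to $0$ as $R,L\to\infty$. Fano's inequality gives $H(I_0\mid\Sigma)\to0$, contradicting (5). ∎

## 4. Moving unmatched vertices

Let $N$ be a matching with finitely many unmatched vertices. Let $\omega$ be its label field, set to $0$ at unmatched black vertices. Let $\omega_\ell(u)$ be the average of $\omega$ over $u+B_\ell$. Call $N$ *regular* if, for some interior $s$,
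$$\lim_{\ell\to\infty}\limsup_{R\to\infty}\langle|\omega_\ell-s|\rangle_R=0.$$
Almost every sample of an ergodic measure with interior drift is regular. Changes on a set of density zero preserve regularity.

The *charge* of a finite vertex set is its number of black vertices minus its number of white vertices. The next lemma is a qualitative relative of the patching theorem of [CSW].

**Lemma 3.** *Let $N$ be regular. Let $W$ be a finite vertex set with the same charge as the set of unmatched vertices of $N$. If $G-W$ has a perfect matching, then it has one that is a finite modification of $N$.*

*Proof.* Delete the edges of $N$ that meet $W$. Now $G-W$ has equally many unmatched vertices of each colour. Augment along finite alternating paths for as long as possible, and suppose that unmatched vertices remain. Let $\pi$ be the resulting partial bijection from black to white vertices, and $\omega$ its label field.

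Let $U$ and $V$ be the black and white vertices of $G-W$ reachable by alternating paths from unmatched black vertices. We view both as subsets of $\mathbb Z^d$. Then
$$V=\pi(U),\qquad U+A\subset V\cup W.$$

*Both $U$ and its complement have positive lower density.* If $U$ were finite, its neighbourhood $V$ in $G-W$ would be smaller than $U$. This is impossible because $G-W$ has a perfect matching.

Take a large finite $U_0\subset U$, and define $U_{k+1}=\pi^{-1}((U_k+A)\setminus W)\subset U$. Since $A-A$ generates $\mathbb Z^d$, the isoperimetric inequality gives
$$|U_{k+1}|\ge|U_k|+c|U_k|^{1-1/d}-|W|.$$
Thus $|U_k|\ge c'k^d$, while $U_k\subset B_{Ck}$ for $k\geq 1$. So $U$ has positive lower density.

The same argument applies to the vertices reachable from unmatched white vertices. The black ones among them lie outside $U$, since there is no augmenting path.

*The boundary of $U$ is small.* For $a\in A$, put $D_a(u)=\mathbf 1_V(u+a)-\mathbf 1_U(u)$. This is nonnegative for all but finitely many $u$. Let $\psi\ge0$ be smooth, compactly supported, and equal to $1$ on $[-1,1]^d$. Put $\Psi(u)=\mathbf 1_U(u)(\nabla\psi)(u/R)$. From $V=\pi(U)$ and Taylor's formula,
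$$\sum_u\psi(u/R)D_a(u)=\frac1R\sum_u\Psi(u)\cdot(\omega(u)-a)+O(R^{d-2}).\tag{6}$$
In particular, $\sum_{B_R}|D_a|=O(R^{d-1})$. We also have
$$\mathbf 1_U(u+a-a')-\mathbf 1_U(u)=D_a(u)-D_{a'}(u+a-a').\tag{7}$$
So the nearest-neighbour boundary of $U$ in $B_R$ has size $O(R^{d-1})$.

Consequently a fixed translation changes $\Psi$ by $O(R^{d-1})$ in $\ell^1$. We may therefore replace $\omega$ by $\omega_\ell$ in (6), with error $O_\ell(R^{d-2})$.

As $s$ is interior, $s=\sum_a\beta_aa$ with all $\beta_a>0$ and $\sum_a\beta_a=1$. Multiplying (6) by $\beta_a$ and summing gives
$$\sum_a\beta_a\sum_{B_R}|D_a|\le\frac CR\sum_{B_{CR}}|\omega_\ell-s|+O_\ell(R^{d-2}).$$
By regularity, the left side is $o(R^{d-1})$. By (7), so is the boundary of $U$ in $B_R$. This contradicts the isoperimetric inequality in a cube, since $U$ and its complement both have positive lower density. ∎

## 5. Flipping the thin lines

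An *end* of a 2-factor is a ray in one of its lines, where rays with finite symmetric difference are identified. An oriented line has one incoming and one outgoing end. Finite modifications preserve the set of ends.

The next lemma uses local approximation in the spirit of Lyons and Schramm [LyS].

**Lemma 4.** *Fix a stationary law on $\Omega^3$ and a translation-invariant real Borel function $\varphi(X,\gamma)$ of a configuration and one of its lines. There is a conull set on which the following holds. If $Y$ is a finite modification of $X$, and lines $\gamma$ of $X$ and $\gamma'$ of $Y$ share an end, then $\varphi(X,\gamma)=\varphi(Y,\gamma')$.*

*Proof.* We may assume that $\varphi$ is bounded. Restrict the measure to the event that $0^\bullet$ lies on a line $\gamma(0)$. Shifting to the next black vertex of that line is a bijection that is piecewise a translation, so it preserves the restricted measure. It also leaves $\varphi(X,\gamma(0))$ invariant.

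Choose local functions $\varphi_n$ within $2^{-n}$ of this function in $L^1$. By Birkhoff's theorem and summability of the errors, almost surely
$$\varphi(X,\gamma)=\lim_n\lim_k\frac1k\sum_{i<k}\varphi_n(T_{u_i}X)$$
whenever $u_0,u_1,\dots$ are consecutive black vertices of a line $\gamma$, in either direction. The right side depends only on the end, and is unchanged by finite modifications of $X$. ∎

**Lemma 5 (a switch).** *Suppose $A$ is not exceptional. There is a finite vertex set $V_0$ of charge zero, containing black terminals $b_1,b_2$ and white terminals $c_1,c_2$, with these properties.*

*(a) Both $G-(V_0\setminus\{b_1,b_2\})$ and $G-(V_0\setminus\{c_1,c_2\})$ have perfect matchings.*

*(b) For each of the three pairings $j$ of the terminals, there is a vertex-disjoint cover $\xi_j$ of $V_0$ by doubled edges and two paths realizing that pairing. The three covers have the same weight.*

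*Proof.* After translating $A$, we can find $0,x,y,z\in A$ with $x,y$ linearly independent and $z\notin\mathbb Zx+\mathbb Zy$.

Indeed, otherwise $d=2$ and every nondegenerate triangle in $A$ has area $1/2$. Relative to one such triangle, the barycentric coordinates of any further point lie in $\{0,\pm1\}$, so they are a permutation of $(1,1,-1)$. Two such points form a triangle of area $1$ with a suitable vertex. Hence there is at most one, and $A$ is exceptional.

Let
$$Q=\{-x,-y,0,x,y,z-y,z,z+x,z+y\},\qquad V_0=Q^\bullet\cup Q^\circ.$$
The terminals are $(z+x)^\bullet$, $(z+y)^\bullet$, $(-x)^\circ$ and $(-y)^\circ$.

For the first matching in (a), use the edges $(z+ke)^\bullet(z+(k+1)e)^\circ$ for $e\in\{x,y\}$ and $k\ge1$. For the second, use the edges $(-(k+1)e)^\bullet(-ke)^\circ$. Use label $0$ everywhere else.

For (b), associate to a sequence $P=(p_0,\dots,p_3)$ the matching consisting of the edges $p_i^\bullet p_{i+1}^\circ$ and the edges $u^\bullet u^\circ$ for $u\in Q\setminus P$. Let $\xi_j$ be the sum of the two matchings in row $j$:

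| $j$ | first sequence | second sequence | $(-y)^\circ$ is joined to |
|---|---|---|---|
| 1 | $-y,\ z-y,\ z,\ z+x$ | $-x,\ 0,\ y,\ z+y$ | $(z+x)^\bullet$ |
| 2 | $-y,\ z-y,\ z,\ z+y$ | $-x,\ 0,\ x,\ z+x$ | $(z+y)^\bullet$ |
| 3 | $-y,\ 0,\ x,\ z+x$ | $-x,\ 0,\ y,\ z+y$ | $(-x)^\circ$ |

In rows 1 and 2 the sequences are disjoint, and the two paths follow them. In row 3 the white terminals are joined through $0^\circ$, and the black terminals through $0^\bullet$. Unused sites carry doubled edges. Each row uses each of the labels $x,y,z$ twice and the label $0$ ten times. ∎

**Proposition 6.** *Suppose $A$ is not exceptional. Let $\lambda$ be an optimal law on $\Omega^3$ under which $M$ and $M'$ are almost surely regular. Suppose that flipping the line through any given vertex, if there is one, preserves $\lambda$-null sets. Then $\lambda$ is invariant under flipping all thin lines.*

*Proof.* Consider the countable Borel equivalence relation on $\Omega^3$ generated by finite modifications and flips of single lines. By hypothesis and the Gibbs property, $\lambda$ is quasi-invariant under it. So every conull set contains a conull, translation-invariant union of classes. We work within such sets throughout.

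On each class, write the Radon–Nikodym cocycle as $m(Y)/m(X)$, where $m>0$ is defined up to a constant. For finite modifications, this ratio is the ratio of weights. Put
$$r(X,\gamma)=m(X^\gamma)/m(X).$$
This function is translation invariant, because $\lambda$ is.

Call a line $\gamma$ of $X$ *neutral* if $r(Y,\gamma)=1$ for every $Y$ obtained from $X$ by flipping finitely many lines. Call an end neutral if its line is. Neutrality of an end is preserved by flips, by definition, and by finite modifications, by Lemma 4. So it is constant on the class. In particular:

(∗) *In every member of a class, the two ends of a line are both neutral or both non-neutral.*

We show that all thin lines are neutral. Fix $X$ with a thin line $\gamma_1$.

**Step 1: every 2-factor $S$ that is a finite modification of $M+M'$ occurs in the class of $X$.** The lines of the two 2-factors give two pairings of the same ends. Discard the common lines. On the finitely many remaining ends, the union of the two pairings is bipartite. (This device also appears in [LM].)

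So we can mark these ends incoming or outgoing, compatibly with both pairings. Flip finitely many lines of $X$ to agree with the marks. Orient the new lines of $S$ by the marks and its new cycles arbitrarily, keeping all other orientations. The result is a finite modification of the flipped $X$.

**Step 2: bringing four rays to the switch.** The union of the thin lines is stationary, so it is almost surely empty or of positive density. Hence there is a second thin line $\gamma_2$.

Delete one edge from each of $\gamma_1$ and $\gamma_2$, and orient all four resulting rays towards infinity. This gives matchings $N_0,N_0'$, where $N_0$ misses two white vertices and $N_0'$ misses two black vertices. Both are regular, since the changes have density zero.

By Lemmas 3 and 5(a), they have finite modifications $N,N'$ that perfectly match $G-(V_0\setminus\{b_1,b_2\})$ and $G-(V_0\setminus\{c_1,c_2\})$, respectively. In $N+N'$, every terminal has one outgoing edge and no incoming edge. Every vertex outside $V_0$ has one of each. Thus four disjoint rays start at the terminals.

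Each $S_j=N+N'+\xi_j$ is a 2-factor and a finite modification of $M+M'$.

**Step 3: these four rays are neutral.** Take any $Y$ in the class with 2-factor $S_1$; one exists by Step 1. Keep its third coordinate, and its orientations away from the switch and the four rays.

Let $I$ be a set of two of the four rays. For either of the two pairings $j$ that join $I$ to its complement, let $Y_{I,j}$ have 2-factor $S_j$, with the rays in $I$ incoming and the other two outgoing. These configurations are connected to $Y$ by flips and finite modifications. Since the $\xi_j$ have equal weights, $m(Y_{I,j})$ depends only on $I$. Call it $m(I)$.

Name the rays $i,k,l,n$ in any order, and take $I=\{i,n\}$. Ray $i$ can be joined to $k$ or to $l$. Lemma 4, applied to $r$ and the end $i$, gives
$$\frac{m(\{k,n\})}{m(\{i,n\})}=\frac{m(\{l,n\})}{m(\{i,n\})}.$$
So $m(I)$ does not depend on $I$, and $r=1$ for both lines of $Y$ through the switch. Since $Y$ was arbitrary, these lines are neutral.

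**Step 4: $\gamma_1$ is neutral.** The oriented graphs $N_0+N_0'$ and $N+N'$ differ in finitely many edges. Discard their common lines. They have the same finite set of remaining ends, with the same orientations.

Count the outgoing non-neutral ends in this set, minus the incoming non-neutral ends. Each line of either graph is a line of a member of the class, so it contributes $0$ by (∗). The count therefore equals the number of non-neutral ends among the four rays, in either graph. By Step 3 it is $0$. So $\gamma_1$ is neutral.

It follows that the involution flipping all thin lines that meet $B_R$ has Radon–Nikodym derivative $1$. Thus it preserves $\lambda$. Let $R\to\infty$. ∎

## 6. Uniqueness for general weights

**Theorem 7.** *Let $d\ge2$, and let $A$ be spanning and not exceptional. Suppose some optimal law on $\Omega$ for the weights $w$ has interior drift. Then it is the only optimal law on $\Omega$, and it has completely positive entropy.*

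*Proof.* Let $X=(M,M',M'')$ have an ergodic optimal law $\lambda$. Let $s,s'$ be the drifts of $M,M'$.

**Cycles.** By the Gibbs property, flipping all cycles contained in $B_R$ preserves $\lambda$. Letting $R\to\infty$, so does flipping all cycles.

**Thick lines.** Their densities sum to at most $1$, and their number is almost surely constant. List them as $\gamma_1,\gamma_2,\dots$ in order of decreasing density, breaking ties uniformly at random. This list is jointly stationary with $X$.

Repeated use of Proposition 2, followed by a limit, shows that flipping $\{\gamma_j:j\in J\}$ preserves the law of $X$ for every fixed index set $J$. The same then holds for an independent random $J$.

**Random flips.** For $0<p<1$, obtain $X_p$ by flipping each line independently with probability $p$. By Lemma 1(a), $X_p$ is optimal. Its law is quasi-invariant under flipping the line through a given vertex, since this changes one coin. We claim that its first two coordinates almost surely have average labels
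$$(1-p)s+ps'\quad\text{and}\quad(1-p)s'+ps.\tag{8}$$

Flipping a component adds $\omega_{M'}-\omega_M$ to $\omega_M$ at its black vertices. Summed over all components, the average change is $s'-s$. By the invariances just proved, the cycles contribute $0$, as do all thick lines together and the randomly selected thick lines. So all thin lines together contribute $s'-s$.

Given $X$, the contribution of the selected thin lines to the average on $B_R$ has mean $p$ times that of all thin lines. Its conditional variance is at most $C|B_R|^{-2}\sum_{\gamma\text{ thin}}|\gamma\cap B_R|^2$. The expectation of this is at most
$$C|B_R|^{-1}\,\mathbb E\big[\,|\gamma(0)\cap B_{2R}|\,;\ 0\text{ lies on a thin line}\,\big],$$
which tends to $0$ by bounded convergence. This proves (8).

**Symmetry.** Suppose $s$ is interior. Then both vectors in (8) are interior, so Proposition 6 applies to $X_p$. Letting $p\to0$ shows that flipping all thin lines preserves $\lambda$. Combining the three kinds of flips gives
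$$(M,M',M'')\overset{\rm law}=(M',M,M'').\tag{9}$$

**Conclusion.** Apply (8) to ergodic components of products of ergodic optimal laws. It shows that the drifts of ergodic optimal laws on $\Omega$ form a convex set. A bounded convex subset of $\mathbb R^d$ contains the barycentre of every probability measure concentrated on it. So, by hypothesis, some ergodic optimal law $\mu$ has interior drift.

Let $(M',M'')$ be any optimal pair, and take an independent $M$ with law $\mu$. Almost every ergodic component of this triple is optimal and has first marginal $\mu$. Hence (9) holds for the triple. It follows that $M'$ has law $\mu$ and is independent of $M''$.

Thus $\mu$ is the only optimal law on $\Omega$, and $\mu\otimes\mu$ is the only optimal law on $\Omega^2$. The relatively independent self-joining of $\mu$ over its Pinsker factor has entropy $2h(\mu)$, so it is optimal. It must be the product, so the Pinsker factor is trivial. ∎

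## 7. Periodic points and the proof of Theorem A

### Proof of Proposition C

Let $H=G_A/\Lambda$ and $n=[\mathbb Z^d:\Lambda]$. Let $Z_H(t)$ be the sum, over all matchings of $H$, of $t^{\#\text{unmatched vertices}}$. Then $Z_H(0)=|\operatorname{Fix}_\Lambda(A)|$.

We recall the argument of [C1]. For adjacent $u,v$, the Heilmann–Lieb inequality [HL] states that
$$Z_{H-u}Z_{H-v}\le Z_HZ_{H-u-v}.$$
To see it, exchange the two matchings along the component of $u$ in their union. By parity, that component does not contain $v$.

By translation invariance and equality of the colour classes, all vertices have the same probability $q=tZ_{H-u}/Z_H$ of being unmatched. Since $Z_{H-u-v}\le Z_H$, we get $q\le t$. As $tZ_H'/Z_H=2nq$, integration gives
$$Z_H(t)\le e^{2nt}Z_H(0).\tag{10}$$

Take a fundamental domain $D$ from the Voronoi cell of $\Lambda$. The cell is convex with inradius tending to infinity, so $D$ has boundary $o(n)$. It therefore carries $e^{(h(A)+o(1))n}$ patterns of $\Omega(A)$. This gives the upper bound on periodic points.

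For the lower bound, delete from each pattern the edges leaving $D$. This map is $e^{o(n)}$-to-one and gives matchings of $H$ with $o(n)$ unmatched vertices. So $Z_H(t)\ge e^{(h(A)-o(1))n}$ for each fixed $t>0$. Apply (10) and let $t\to0$.

Now suppose $0\in A=-A$, and let $B$ be a box. We use a superposition argument as in [KRS]. Let $z(I,J)$ count the matchings of $B^\bullet\cup B^\circ$ that miss exactly $I^\bullet$ and $J^\circ$. Truncating patterns as above, we find $I,J$ in a boundary layer of fixed width with $z(I,J)\ge e^{(h(A)-o(1))|B|}$. Inversion gives $z(I,J)=z(J,I)$.

Add a matching of each of these two types, and then add the label-$0$ edges at $I$ and at $J$, with multiplicity. The result is a 2-factor of the box. A 2-factor with $c$ cycles arises at most $2^{c+|I|+|J|}$ times, and it splits into two perfect matchings in $2^c$ ways. Hence
$$z(I,J)^2\le2^{|I|+|J|}z(\emptyset,\emptyset)^2.$$
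This gives the lower bound for permutations of $B$. Extending them by the identity gives the upper bound. ∎

### The drift is interior

**Lemma 8.** *If $d\ge2$ and $A$ is spanning, every ergodic measure of maximal entropy has interior drift.*

*Proof.* Otherwise such a measure uses only labels from the set $F$ of points of $A$ on some facet of $\operatorname{conv}A$. So it suffices to prove $h(F)<h(A)$. We have $|F|\ge2$. After translation, some linear *height* function vanishes on $F$ but not at some $a\in A$.

Let $M\in\Omega(F)$. A *move at $u$* switches $M$ along an alternating path in $G_F$ from $u^\bullet$ to some $v^\circ$, whose first and last edges are in $M$. It leaves exactly these two vertices unmatched. The *short* move uses a single edge, and has $v\in u+F$.

There is also a *long* move, with $v\notin u+F$ and length at most $2|F|+1$. Indeed, the set $V$ of possible endpoints contains the $M$-partners of $V-F$. So $V$ is infinite, because $|V-F|>|V|$ for finite nonempty $V$. Take a shortest path ending outside $u+F$.

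Fix one long move for each $(M,u)$. Let $K$ bound the number of paths of length at most $2|F|+1$ from a vertex.

A *chain* consists of $k$ short or long moves. The $i$th goes from $u_i$ to $v_i$, where $u_{i+1}=v_i-a$, and we add the edges $u_{i+1}^\bullet v_i^\circ$ for $i<k$. The moves occur at different heights, so they do not interfere. A chain leaves two vertices unmatched and stays in a cube of side $Ck$ around $u_1$, for a fixed integer $C$.

Put $t=(Ck)^{-d}$. Partition a large torus with $n$ sites into $tn$ such cubes. For each periodic $M\in\Omega(F)$, perform one chain from the centre of each cube, in all possible ways. Give each choice mass $K^{-\#\text{long moves}}$. The total mass is $|\operatorname{Fix}_\Lambda(F)|(1+1/K)^{ktn}$.

The $a$-edges and unmatched vertices of the result reveal all $u_i$ and $v_i$, and hence which moves were long. A short move can be undone in one way, and a long move in at most $K$ ways. So each resulting matching receives mass at most $1$. It has $2tn$ unmatched vertices. By (10) and Proposition C,
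$$h(A)+2t\ge h(F)+t\big(k\log(1+1/K)+2\log t\big).$$
For large $k$ this gives $h(A)>h(F)$. ∎

### Proof of Theorem A

Part 1, and part 4 for $\mu_A$, follow from Lemma 8 and Theorem 7 with $w\equiv1$.

For part 2 we use a standard fact:

(†) *Let $\mathcal P_\Lambda$ be nonempty translation-invariant sets of $\Lambda$-periodic configurations, with $\Lambda\to\infty$. Every weak limit of their uniform measures has entropy at least $\liminf[\mathbb Z^d:\Lambda]^{-1}\log|\mathcal P_\Lambda|$.*

Indeed, Shearer's inequality bounds the entropy per site of the marginal on any fixed cube from below by $[\mathbb Z^d:\Lambda]^{-1}\log|\mathcal P_\Lambda|$, once the cube embeds in the torus. This bound passes to the limit. Part 2 now follows from (†), Proposition C and part 1.

Finally, let $\operatorname{ent}(s)$ be the maximal entropy at drift $s$. It is attained by upper semicontinuity, and it is concave because entropy is affine. For interior $s$, choose $b\in\mathbb R^d$ such that $s$ maximizes $s'\mapsto\operatorname{ent}(s')+b\cdot s'$.

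Every entropy maximizer with drift $s$ is then optimal for $w(a)=e^{b\cdot a}$. By Theorem 7, it is unique and has completely positive entropy. If $\operatorname{ent}$ were affine on a segment with midpoint $s$, the maximizers at its endpoints would also be optimal for $w$, contradicting uniqueness. ∎

## 8. Proof of Theorem B

After normalization, $A$ is spanning and $\phi$ is a coordinate projection. We can forget one coordinate at a time. So for the assertion about $\phi$, it suffices to consider $A\subset\mathbb Z^{d+1}$ and $A'=\phi A\subset\mathbb Z^d$, and to prove $h(A)\le h(A')$, strictly when $d\ge2$.

Each edge of $G_{A'}$ has a label lifting to a unique element of $A$. Call a closed walk *odd* if the last coordinates of its lifted labels have odd sum. An odd closed walk exists: project a path from $0^\bullet$ to $e_{d+1}^\bullet$ in the connected graph $G_A$.

**The weak inequality.** We follow [C2]. Write $\operatorname{pm}$ for the number of perfect matchings. A perfect matching of a 2-lift of a finite bipartite graph projects to a 2-factor. A doubled edge has one possible preimage. A cycle has two if it lifts to two cycles, and none otherwise.

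So $\operatorname{pm}$ of the lift counts the pairs of perfect matchings of the base whose cycles all lift trivially. In particular, it is at most the square of $\operatorname{pm}$ of the base.

Let $L$ be a large power of $2$, and put $H_L=G_A/(L\mathbb Z^d\times2\mathbb Z)$. Successive 2-lifts give
$$\operatorname{pm}(G_A/L\mathbb Z^{d+1})\le\operatorname{pm}(H_L)^{L/2}\le\operatorname{pm}(G_{A'}/L\mathbb Z^d)^L.\tag{11}$$
Proposition C gives $h(A)\le h(A')$.

**Strictness for $d\ge2$.** Suppose equality holds. The number $\operatorname{pm}(H_L)$ counts pairs of perfect matchings of $G_{A'}/L\mathbb Z^d$ with no odd cycle. By (11) and (†), there is a measure of maximal entropy on $\Omega(A')^2$ under which $M+M'$ almost surely has no odd cycle. By Lemma 8, $M$ and $M'$ are almost surely regular.

Every edge belongs to a perfect matching with constant label. By Lemma 3, it therefore belongs to a perfect matching that is a finite modification of $M$. Direct the edges of $M$ from black to white, and all other edges from white to black. Then every edge outside $M$ lies on a directed cycle. So does every edge of $M$, since all degrees are at least $2$.

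Some directed cycle $C$ is odd. Otherwise, in an odd closed walk we could replace every backward step by the rest of a directed cycle, without changing parity. The result would be an odd directed closed walk, which decomposes into directed cycles, a contradiction.

The cycle $C$ alternates with respect to $M$, so $G_{A'}-V(C)$ has a perfect matching. By Lemma 3, some finite modification of $M'$ perfectly matches that graph. Complete it with the edges of $C\setminus M$.

Thus almost every pair $(M,M')$ has a finite modification containing an odd cycle. By the Gibbs property, odd cycles have positive probability. This is a contradiction.

**Simplices.** Every $n$-point set is an affine image of an affinely independent $n$-point set, which has dimension $n-1$. This proves the first assertion of Theorem B for $n\ge4$. Sets with $n\le2$ are affinely independent. It remains to show $h(A)>h_3$ for $A=\{0,a,b\}\subset\mathbb Z$ with $0<a<b$.

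Let $p_\theta(z)=1+e^{i\theta}z^a+z^b$. By Jensen's formula, its logarithmic Mahler measure is the continuous function
$$m(\theta)=\sum_{p_\theta(z)=0}\log^+|z|.$$
As in [LiS], we bound a determinant by a permanent. Applied to circulant matrices of size $N>b$, this gives
$$|\operatorname{Fix}_{N\mathbb Z}(A)|\ge\prod_{z^N=1}|p_\theta(e^{i\tau}z)|\qquad\text{for all real }\theta,\tau.$$
Take logarithms, average over $\tau$, and let $N\to\infty$. We obtain $h(A)\ge m(\theta)$ for all $\theta$. The mean of $m(\theta)$ is the Mahler measure of $1+x+y$, which is $h_3$ by [E]. So it suffices to show that $m$ is not constant.

Let $\zeta=e^{2\pi i/3}$. Choose $z_0$ with $z_0^b=\zeta^2$, and $\theta_0$ with $e^{i\theta_0}z_0^a=\zeta$. Then $p_{\theta_0}$ has a root on the unit circle. At every such root, its three terms are $1,\zeta^{\pm1},\zeta^{\mp1}$. So the root is simple and satisfies
$$\frac{d\log z}{d\theta}=\frac{-i}{a+b\zeta^{\pm1}},$$
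which has nonzero real part.

Each root on the unit circle therefore contributes a positive jump to the derivative of $m$ at $\theta_0$. The remaining roots together contribute a smooth function. Hence $m$ is not constant, and $h(A)\ge\max m>h_3$. ∎
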